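\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\sloppy
\title{On the postulation of general fat points in $\PP^d$\\
outside a thin window}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Following Fr\"oberg, Iarrobino conjectured a formula for the dimension of
the space of forms of degree $\delta$ on $\PP^d$ with multiplicity $\mu$ at
$r$ general points. For all $d\geq 2$ and all $r\geq 100d^4$, we compute this
dimension outside a window around the conjectured critical value of
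$\mu/\delta$, of asymptotic width $32d^2/r$. The formula is exact on one side
of the window, and there are no forms on the other side. This locates the
Waldschmidt constant of the points, in particular in the range $r<2^d$ where
conjectures of Nagata type do not apply. We prove a similar statement for
unequal multiplicities, with a window exponentially thin in $d$.

\section{Introduction}

How many independent forms of degree $\delta$ on $\PP^d$ have multiplicities
at least $\mu_1,\dots,\mu_r$ at general points $p_1,\dots,p_r$? We work over
$\CC$ and, as in \cite{Ev}, we call this number
$l(d,\delta,\mu_1,\dots,\mu_r)$, or $l(d,\delta,\mu^r)$ if all the
multiplicities are equal to $\mu$.

Subtracting the number of conditions from the number of coefficients is not
enough, since large multiplicities force the forms to vanish along the linear
spaces spanned by the points. Put $N(k)=\binom{k+d}{d}$ for $k\geq0$ and
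$N(k)=0$ for $k<0$. For $0\leq\mu_i\leq\delta$, the count which takes these
linear spaces into account is
$$
\lambda(d,\delta,\mu_1,\dots,\mu_r)=\sum_{T\subset\{1,\dots,r\}}
(-1)^{|T|}N\Big(\delta-\sum_{i\in T}e_i\Big),\qquad e_i=\delta-\mu_i+1 .
$$
This is the linear virtual dimension of \cite{Ch,BDP}. It is also the
coefficient of $t^\delta$ in Fr\"oberg's series
$\prod(1-t^{e_i})/(1-t)^{d+1}$ \cite{Fr}, while $l$ is the dimension in degree
$\delta$ of the quotient of the polynomial ring by the powers
$\ell_i^{e_i}$ of general linear forms \cite{EI}. For equal multiplicities,
Iarrobino \cite{Ia} conjectured that, as $\delta$ increases with $\delta-\mu$
fixed, $l=\lambda$ until $\lambda$ ceases to be positive, and $l=0$
afterwards. He excluded some cases with few points, and Chandler \cite{Ch}
found further exceptions, again with few points.

When $\delta\to\infty$ and $\mu/\delta\to t$, the ratio $\lambda/N(\delta)$
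tends to
$$
\phi(t)=\sum_{k=0}^r(-1)^k\binom rk\big(1-k(1-t)\big)_+^d,
\qquad\mbox{where } u_+=\max(u,0).
$$
We have $\phi(0)=1$ and $\phi(1)=0$. Let us call \emph{critical slope} the
smallest zero $\sigma=\sigma(d,r)$ of $\phi$ in $[0,1]$. It is the conjectural
value of $1/\hat\alpha$, where
$\hat\alpha=\inf\{\delta/\mu:\ l(d,\delta,\mu^r)\neq0\}$ is the Waldschmidt
constant of the points.

If $r\geq2^d$, then $\sigma=r^{-1/d}$, and one recovers the conjecture of
Nagata and its extension to $\PP^d$ by Iarrobino. Evain \cite{Ev} proved this
extension when $r$ is a $d$-th power. Recently OpenAI proved Nagata's
conjecture, and the equality $\hat\alpha=r^{1/d}$ for large $r$ \cite{OAI};
Ito's account \cite{It} shows that $r\geq3^d$ is sufficient. These results
amount to the nefness of a divisor on the blow-up of the points.

If $r<2^d$, then $\sigma>1/2$. The critical divisor is negative on the lines
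joining the points, and more and more terms of $\phi$ matter as $r$ decreases.
In this range, apart from small configurations, we know only of lower bounds
for $\hat\alpha$ aimed at the conjectures of Chudnovsky and Demailly
\cite{DSS,BN}. As for the dimension itself, it is known for double points and
in degrees large compared with the multiplicities \cite{AH}. The equality
$l=\lambda$ is proved in \cite{BDP,DP} under hypotheses which imply
$\sum\mu_i\leq d(\delta+1)$.

We prove Iarrobino's formula up to a small distance from the critical slope,
and the vanishing just beyond it, as soon as the number of points exceeds a
polynomial in the dimension.

\begin{thm}\label{thm:equal}
Let $d\geq2$, $r\geq100d^4$, $\delta\geq1$ and $\eps=16d^2/r$.
\begin{itemize}
\item[(i)] If $\mu\geq(\sigma+\eps)\delta$, then $l(d,\delta,\mu^r)=0$.
\item[(ii)] If $\mu+d\leq(\sigma-\eps)(\delta+d+1)$, then
$l(d,\delta,\mu^r)=\lambda(d,\delta,\mu^r)$.
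\end{itemize}
Moreover $\sigma\leq1/\hat\alpha\leq\sigma+\eps$.
\end{thm}

In large dimension the multiplicities may be arbitrary, provided they are not
too close to the degree, and no condition on $r$ is needed.

\begin{thm}\label{thm:mixed}
For every $\xi\in(0,1/2]$ there are $c>0$ and $d_0$ such that the following
holds for all $d\geq d_0$, all $\delta\geq1$, all $r$ and all
$\mu_1,\dots,\mu_r$.
\begin{itemize}
\item[(i)] If $\mu_i\leq(1-\xi)\delta$ for all $i$ and
$\sum\mu_i^d\geq(1+\exp(-cd))\delta^d$, then
$$l(d,\delta,\mu_1,\dots,\mu_r)=0.$$
\item[(ii)] If $\mu_i+d\leq(1-\xi)(\delta+d+1)$ for all $i$ and
$\sum(\mu_i+d)^d\leq(1-\exp(-cd))(\delta+d+1)^d$, then
$$l(d,\delta,\mu_1,\dots,\mu_r)=\lambda(d,\delta,\mu_1,\dots,\mu_r).$$
\end{itemize}
\end{thm}

Both theorems come from one principle: if a system is not empty, then the
formula holds for all the systems whose multiplicities are proportionally a
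little smaller. For $x\in\QQ_{>0}^r$, let $W_k(x)$ be the space of forms of
degree $k$ with multiplicity at least $(1-x_i)k$ at $p_i$ for all $i$, the
points being very general. We say that $x$ is \emph{effective} in $\PP^d$ if
$W_k(x)\neq0$ for some $k>0$. We put $x_T=\sum_{i\in T}x_i$, and we let
$\kappa(x)$ be the largest cardinality of a set $T$ with $x_T<1$.

\begin{thm}\label{thm:main}
Let $x$ be effective in $\PP^d$, and suppose that each value taken by the
$x_i$ is taken at least $R$ times. Let $\kappa$ be an integer with
$\max(1,\kappa(x))\leq\kappa\leq d/2$, and put
$$\eps_0=4d\,(d/R)^{1-(\kappa-1)/d}.$$
Then $l(d,\delta,\mu_1,\dots,\mu_r)=\lambda(d,\delta,\mu_1,\dots,\mu_r)$
whenever $0\leq\mu_i\leq\delta$ and
$$\frac{\delta-\mu_i+1}{\delta+d+1}\geq x_i+\eps_0\quad\mbox{for all }i.$$
\end{thm}

The proof of theorem \ref{thm:main} keeps the points general. Its core is
lemma \ref{lm:key}: after a slight decrease of the multiplicities, the base
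locus lies in the linear spans of the points. Differentiating a form with
respect to moving points goes back to Xu \cite{Xu} and to Ein, K\"uchle and
Lazarsfeld \cite{EKL}, from whom we also take the use of a component common to
two successive base loci. Our addition is to attach to such a component a
canonical set of points, in the manner of Harder and Narasimhan. If this set
were large, permuting the points would produce more components than B\'ezout's
theorem allows. Since it is small, projective invariance puts the component in
a linear span. We then work on the blow-up of the spans, as do Brambilla,
Dumitrescu and Postinghel \cite{BDP,DP}. Theorem \ref{thm:mixed} uses in
addition the collisions of Evain \cite{Ev}.

\begin{rem}
We prove nothing inside the windows, so the full conjecture is not settled
here. For $r\geq3^d$, part (i) of theorem \ref{thm:equal} is weaker than
\cite{OAI,It}.
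\end{rem}

\section{Linear spans and their blow-up}

This section reduces the equality $l=\lambda$ to the positivity of a divisor
$D(y)$ on a blow-up of $\PP^d$.

\subsubsection*{Multiplicities and projections}

Let $\Lambda_T$ be the span of the points $p_i$, $i\in T$, and let
$\partial_i$ be the derivative along a vector representing $p_i$. A form $F$
of degree $k$ has multiplicity at least $k-a$ at $p_i$ if and only if
$\partial_i^{a+1}F=0$. When $p_i$ is the $i$-th coordinate point, this means
$\deg_{X_i}F\leq a$. Taking the $p_i$, $i\in T$, as coordinate points, we get
for $|T|\leq d$:
\begin{equation}\label{eq:span}
\mbox{every $F\in W_k(x)$ has order at least $(1-x_T)k$ along $\Lambda_T$.}
\end{equation}

\begin{lm}\label{lm:proj}
If $x$ is effective in $\PP^d$, $|T|<d$ and $x_T<1$, then
$\big(x_j/(1-x_T)\big)_{j\notin T}$ is effective in $\PP^{d-|T|}$.
\end{lm}

\begin{proof}
By iteration it is enough to treat $T=\{1\}$. Take $0\neq F\in W_k(x)$ with
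all the $kx_i$ integral, and let $b\leq kx_1$ be maximal such that
$G=\partial_1^bF\neq0$. Then $G$ is a form of degree $k-b\geq k(1-x_1)$ on the
projection of $\PP^d$ from $p_1$. It satisfies $\partial_j^{kx_j+1}G=0$ for all
$j\neq1$, and the projected points are very general.
\end{proof}

\subsubsection*{The blow-up}

Let $y\in\QQ^r_{>0}$ satisfy $\kappa(y)\leq d/2$, and let $\KK$ be the set of
non-empty $T$ with $y_T<1$. For $T,U\in\KK$ we have
$\Lambda_T\cap\Lambda_U=\Lambda_{T\cap U}$, and $\Lambda_T$ has codimension at
least two. Let $X\to\PP^d$ be obtained by blowing up the strict transforms of
the $\Lambda_T$, $T\in\KK$, in order of increasing dimension. Denote by $H$
the hyperplane class and by $E_T\subset X$ the prime exceptional divisor
corresponding to $\Lambda_T$. We use the following standard facts
(\cite{DCP}, see also \cite[\S2]{DP}).
\begin{itemize}
\item $X$ is smooth and projective, $\sum E_T$ has simple normal crossings,
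and $E_T$ meets $E_U$ only if $T\subset U$ or $U\subset T$.
\item The order along $E_T$ is the order along $\Lambda_T$, so that
$K_X=-(d+1)H+\sum(d-|T|)E_T$.
\item The ideal of $\Lambda_T$ pulls back to $\OO_X(-\sum_{U\subset T}E_U)$.
\end{itemize}
Here and below, the indices of the exceptional divisors run in $\KK$. For
$T\in\KK\cup\{\emptyset\}$, the last fact shows that the projection from
$\Lambda_T$ is a morphism $\pi_T:X\to\PP^{d-|T|}$, given by the nef divisor
$$M_T=H-\sum_{U\subset T}E_U.$$
For $U\supset T$, let $\bar\Lambda_U\subset\PP^{d-|T|}$ be the span of the
projections of the $p_j$, $j\in U\setminus T$. If moreover
$U\in\KK\cup\{\emptyset\}$, the same fact shows that
\begin{equation}\label{eq:pull}
\mbox{the ideal of $\bar\Lambda_U$ pulls back by $\pi_T$ to }
\OO_X\Big(-\sum_{V\subset U,\ V\not\subset T}E_V\Big).
\end{equation}
We define
$$
D(y)=H-\sum_T(1-y_T)E_T,\qquad D_S=H-\sum_{T\subset S}(1-y_T)E_T .
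$$
Comparing the coefficients, we find for $S\in\KK\cup\{\emptyset\}$:
\begin{equation}\label{eq:DS}
D_S=(1-y_S)M_S+\sum_{i\in S}y_iM_{S\setminus\{i\}} .
\end{equation}

\subsubsection*{Iarrobino's formula and nefness}

The Euler characteristic in the next proof was computed by Dumitrescu and
Postinghel \cite{DP} for strict transforms of effective divisors. We give a
direct argument adapted to our divisor.

\begin{prop}\label{prop:red}
Let $0\leq\mu_i\leq\delta$, $\Delta=\delta+d+1$ and
$y_i=(e_i+\frac1{2d})/\Delta$. If $\kappa(y)\leq d/2$ and $D(y)$ is nef and
big, then
$l(d,\delta,\mu_1,\dots,\mu_r)=\lambda(d,\delta,\mu_1,\dots,\mu_r)$.
\end{prop}

\begin{proof}
For $T\in\KK$, the integral part of $\Delta(1-y_T)$ is
$k_T=\Delta-e_T-1\geq0$. For $S\subset\{1,\dots,r\}$, let $\LL_S$ be the line
bundle associated with
$$
K_X+\lceil\Delta D_S\rceil=\delta H-\sum_{T\subset S}(\delta-e_T+|T|)E_T
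+\sum_{T\not\subset S}(d-|T|)E_T .
$$
All the singletons belong to $\KK$, and $\delta-e_i+1=\mu_i$. By the argument
for (\ref{eq:span}), the conditions along the larger spans follow from those
at the points. Thus $H^0(\LL_S)$ is the space of forms of degree $\delta$ with
multiplicity at least $\mu_i$ at $p_i$ for $i\in S$.

Suppose that $S\in\KK\cup\{\emptyset\}$ or $S=\{1,\dots,r\}$. Then $D_S$ is
nef, by (\ref{eq:DS}) or by hypothesis, and it is big since $D_S\geq D(y)$.
The Kawamata--Viehweg theorem \cite[9.1.18]{La} gives
$h^0(\LL_S)=\chi(\LL_S)$.

In the Grothendieck ring of $X$ we have
$[\LL_S]=[\LL_\emptyset]\prod_{T\subset S}(1-u_T)$, where
$u_T=[\OO_{k_TE_T}]$. A product of classes $u_T$ is zero unless the indices
form a chain. We expand the product and group the chains according to their
largest element. This gives integers $\chi_T$, independent of $S$, such that
$$
\chi(\LL_S)=\sum_{T\in\KK\cup\{\emptyset\},\ T\subset S}\chi_T .
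$$
If $S\in\KK\cup\{\emptyset\}$, then $h^0(\LL_S)$ is the number of monomials
of degree $\delta$ divisible by no $X_i^{e_i}$, $i\in S$. This number is
$\sum_{T\subset S}(-1)^{|T|}N(\delta-e_T)$. By induction on $|T|$ we get
$\chi_T=(-1)^{|T|}N(\delta-e_T)$.

Finally, let $T$ be non-empty with $e_T\leq\delta$. Its non-empty subsets of
cardinality at most $d$ belong to $\KK$. As $\kappa(y)<d$, this forces
$|T|<d$ and $T\in\KK$. Hence the sum obtained for $S=\{1,\dots,r\}$ contains
all the non-zero terms of $\lambda$.
\end{proof}

\section{Base loci}

To test $D(y)$ on curves we need forms which do not vanish on them. They are
provided by the following lemma, which we shall apply to $\PP^d$ and to its
projections.

\begin{lm}\label{lm:key}
Let $1\leq q\leq n$ be integers, and let $R$ and $\theta\geq1$ be real numbers
such that
$$
2n\theta\leq R\qquad\mbox{and}\qquad\theta^n<\Big(\frac R{q+1}\Big)^{q+1}.
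$$
Let $x$ be effective in $\PP^n$, each of its values being taken at least $R$
times. Let $y\in\QQ^r$ satisfy $y_i>x_i+n/\theta$ for all $i$. Then, for some
$k>0$, the base locus of $W_k(y)$ is contained in the union of the spans
$\Lambda_U$ with $|U|\leq q$.
\end{lm}

\begin{proof}
It is enough to prove this for the generic points
$p_i=(1:t_{i1}:\dots:t_{in})$, over the field $L=\CC(t_{11},\dots,t_{rn})$.
Choose positive integers $k,\eta$ such that the $kx_i$ are integers,
$W_k(x)\neq0$, $k/\eta\leq\theta$ and $x_i+n\eta/k\leq y_i$ for all $i$. For
$0\leq j\leq n$, let $W^j$ be the $L$-vector space of forms of degree $k$ with
multiplicity at least $k(1-x_i)-j\eta$ at each $p_i$, and let
$Z_j\subsetneq\PP^n_L$ be its base locus. Since $W^n\subset W_k(y)$, it
suffices to put each irreducible component $\Gamma_n$ of $Z_n$ in a span.

Choose components $\Gamma_j$ of $Z_j$ with
$\Gamma_n\subset\dots\subset\Gamma_0$. These $n+1$ varieties have dimensions
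between $0$ and $n-1$, so $\Gamma_j=\Gamma_{j+1}$ for some $j$. We fix this
$j$, put $\Gamma=\Gamma_j$, and prove that $\Gamma\subset\Lambda_U$ with
$|U|\leq q$.

\medskip\noindent
\underline{Step 1: $\Gamma$ has few conjugates.}
Let $\mathfrak S$ be the group of permutations of the indices which preserve
$x$. It acts on $L$ and preserves $W^j$ and $W^{j+1}$. The conjugates of
$\Gamma$ under $\mathfrak S$ are therefore components of both $Z_j$ and
$Z_{j+1}$, all of the same codimension $h$.

If $F\in W^j$, the product of a partial derivative of $F$ of order
$s\leq\eta$ by a monomial of degree $s$ lies in $W^{j+1}$. So $F$ has order at
least $\eta$ along every conjugate. Over $\bar L$, intersect a general
$h$-plane with $h$ general members of $W^j$. The intersection is finite away
from $Z_j$. Each conjugate contributes at least one isolated point, with
multiplicity at least $\eta^h$, and distinct conjugates give distinct points.
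By B\'ezout's theorem \cite[\S12.3]{Fu}, the multiplicities of the isolated
points add up to at most $k^h$. Hence $\Gamma$ has at most
$(k/\eta)^h\leq\theta^n$ conjugates.

\medskip\noindent
\underline{Step 2: the set $U$.}
Let $z$ be the generic point of $\Gamma$, written in an affine chart. For
$T\subset\{1,\dots,r\}$, write $p_T=(p_i)_{i\in T}$ and put
$$
\iota(T)=n-\trdeg\big(\CC(z,p_T)/\CC(p_T)\big)
=n+n|T|-\trdeg_\CC\CC(z,p_T).
$$
Thus $0\leq\iota(T)\leq n$. The transcendence degree is submodular, so the
function $g(T)=\theta\,\iota(T)-|T|$ satisfies
$$
g(T\cup T')+g(T\cap T')\geq g(T)+g(T').
$$
The union of two sets on which $g$ is maximal is then again such a set. Let
$U$ be the largest one. From $g(U)\geq g(\emptyset)\geq0$ we get
$|U|\leq n\theta\leq R/2$.

The set attached in this way to a conjugate $s\Gamma$ is $sU$. By step 1, the
orbit of $U$ under $\mathfrak S$ has at most $\theta^n$ elements. Its
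cardinality is $\prod_a\binom{R_a}{u_a}$, where $a$ runs through the values of
$x$, $R_a\geq R$ is the number of indices with $x_i=a$, and $u_a\leq R_a/2$ of
these lie in $U$. If $|U|>q$, choose integers $0\leq v_a\leq u_a$ with sum
$q+1$. Then
$$
\prod_a\binom{R_a}{u_a}\geq\prod_a\binom{R_a}{v_a}
\geq\Big(\frac R{q+1}\Big)^{q+1}>\theta^n,
$$
which is impossible. So $|U|\leq q$.

\medskip\noindent
\underline{Step 3: $\iota(U)>0$.}
Suppose that $\iota(U)=0$. Then the maximum of $g$ is zero, and therefore
$\iota(T)=0$ whenever $|T|<\theta$. We shall construct an element of $W^{j+1}$
which does not vanish on $\Gamma$.

The derivation $\partial/\partial t_{im}$ acts on the coefficients of forms.
It lowers the multiplicity at $p_i$ by at most one, and it does not lower the
multiplicities at the other points. We claim the following.

\smallskip
$(*)$ \emph{If $\iota(T)=0$ and $F\neq0$ has order $\nu>0$ along $\Gamma$,
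then some $\partial F/\partial t_{im}$ with $i\notin T$ has order $\nu-1$
along $\Gamma$.}
\smallskip

Let $(\OO,\mathfrak m)$ be the local ring of $\PP^n_L$ at $z$. Since
$\iota(T)=0$, it contains the field $K$ of rational functions in the affine
coordinates of the chart and in the $t_{im}$, $i\in T$. It is thus a
localisation of the polynomial ring $K[t_{im}:i\notin T]$. In characteristic
zero, the map
$\mathfrak m/\mathfrak m^2\to\Omega_{\OO/K}\otimes\OO/\mathfrak m$ is
injective. So the $\partial/\partial t_{im}$, $i\notin T$, span the dual of
$\mathfrak m/\mathfrak m^2$. They induce the corresponding directional
derivatives on the graded ring $\mathrm{Sym}(\mathfrak m/\mathfrak m^2)$, and
one of them does not kill the initial form of $F$. This proves $(*)$.

Start with a non-zero $F\in W^j$. Its order along $\Gamma$ is at most $k$. We
lower this order by repeated use of $(*)$, taking for $T$ at each stage the set
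of indices which have already been used $\eta$ times. As long as the order is
positive, fewer than $k$ derivations have been performed. Then
$|T|<k/\eta\leq\theta$, so $\iota(T)=0$ and the process can continue. It ends
with a form which does not vanish on $\Gamma$. No index has been used more
than $\eta$ times, so this form lies in $W^{j+1}$. This contradicts
$\Gamma\subset Z_{j+1}$.

\medskip\noindent
\underline{Step 4: $\Gamma\subset\Lambda_U$.}
The closure of $Z_j$ in $\PP^n\times(\PP^n)^r$ is invariant under the diagonal
action of $PGL_{n+1}(\CC)$. As this group is connected, the closure of the
component $\Gamma$ is invariant too. So is its image $Y$ in
$\PP^n\times(\PP^n)^U$, which has codimension $\iota(U)>0$. Since $|U|\leq n$,
the linearly independent $(|U|+1)$-tuples form a dense orbit, and $Y$ cannot
meet this orbit. The points $p_i$, $i\in U$, are independent, hence
$z\in\Lambda_U$.
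\end{proof}

\subsection{Positivity of $D(y)$}

\begin{prop}\label{prop:nef}
Let $x,R,\kappa,\eps_0$ be as in theorem \ref{thm:main}, with $\eps_0<1$. If
$y\in\QQ^r$ satisfies $y_i>x_i+\eps_0$ for all $i$, then $D(y)$ is nef and
big.
\end{prop}

\begin{proof}
We have $\kappa(y)\leq\kappa\leq d/2$, so $X$ is defined. By (\ref{eq:span}),
a multiple of $H-\sum(1-x_T)E_T$ is effective. Since
$1-y_T\leq(1-\eps_0)(1-x_T)$, the class $D(y)$ is the sum of $\eps_0H$ and an
effective class. Thus it is big.

Let $C\subset X$ be an irreducible curve. The sets $U$ with $C\subset E_U$
form a chain. Let $T$ be the largest one, or $T=\emptyset$ if there is none.
Then no $E_V$ with $V\not\subset T$ contains $C$, and such an $E_V$ meets $C$
only if $V\supsetneq T$. For $i\in T$, the morphism $\pi_{T\setminus\{i\}}$
contracts $E_T$ to a point by (\ref{eq:pull}), so
$M_{T\setminus\{i\}}\cdot C=0$. Put $\bar y_j=y_j/(1-y_T)$ for $j\notin T$.
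Formula (\ref{eq:DS}) for $D_T$ gives
$$
D(y)\cdot C=(1-y_T)\Big(M_T-\sum_{U\in\mathcal U}
(1-\bar y_{U\setminus T})E_U\Big)\cdot C,
$$
where $\mathcal U$ is the set of $U\supsetneq T$ such that $E_U$ meets $C$.
Let $n=d-|T|$. To prove $D(y)\cdot C\geq0$, it suffices to find a form $G$ on
$\PP^n$, of some degree $k>0$, such that
\begin{itemize}
\item $G$ does not vanish identically on $\pi_T(C)$,
\item $G$ has order at least $k(1-\bar y_{U\setminus T})$ along
$\bar\Lambda_U$ for all $U\in\mathcal U$.
\end{itemize}
Indeed, $\pi_T^*\mathrm{div}(G)-k\sum_{\mathcal U}(1-\bar y_{U\setminus T})E_U$
is then effective and its support does not contain $C$.

Put $q=d-\kappa\leq n$ and $\theta=d/\eps_0=\frac14(R/d)^{(q+1)/d}$. We have
$\theta>1$, hence $R>d$. By lemma \ref{lm:proj}, the vector
$\bar x_j=x_j/(1-x_T)$ is effective in $\PP^n$. Each of its values is taken at
least $R-\kappa\geq R/2$ times, and
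$\bar y_j>\bar x_j+\eps_0\geq\bar x_j+n/\theta$. Since $q+1\leq d$,
$$
2n\theta\leq\frac R2,\qquad
\theta^n\leq4^{-d}\Big(\frac Rd\Big)^{q+1}<\Big(\frac{R/2}{q+1}\Big)^{q+1}.
$$
So lemma \ref{lm:key} applies to $\bar x$ and $\bar y$, with $R/2$ in place of
$R$. If $\pi_T(C)$ lies in no span of at most $q$ projected points, some
$G\in W_k(\bar y)$ does not vanish on it, and we conclude by (\ref{eq:span}).

Otherwise $\pi_T(C)\subset\bar\Lambda_{T\cup S}$ for a set $S$ disjoint from
$T$ with $|S|\leq q$. We take $S$ minimal and make two observations.

First, $\bar y_S\geq1$. If not, $T\cup S\in\KK$, and by (\ref{eq:pull}) the
curve $C$ lies in some $E_V$ with $V\not\subset T$.

Second, every $U\in\mathcal U$ is contained in $T\cup S$. Put
$U'=U\cap(T\cup S)$. The points indexed by $U\cup S$ are independent, since
there are at most $\kappa+q=d$ of them. So $\bar\Lambda_U$ and
$\bar\Lambda_{U'}$ cut the same subscheme on $\bar\Lambda_{T\cup S}$. The two
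divisors given by (\ref{eq:pull}) for $U$ and $U'$ then cut the same divisor
on $C$. Their difference is effective, hence disjoint from $C$. It would
contain $E_U$ if $U'\neq U$. Thus $U'=U$.

Take the projections of the $p_j$, $j\in S$, as coordinate points. By the
first observation, for a suitable $k$ there is a monomial $G$ of degree $k$ in
the variables $X_j$, $j\in S$, with $\deg_{X_j}G\leq k\bar y_j$. It does not
vanish on $\pi_T(C)$, since $S$ is minimal. It has the required orders by the
second observation.
\end{proof}

\section{Conclusion of the proofs}

\subsection{Proof of theorems \ref{thm:main} and \ref{thm:equal}}

The inequalities assumed in theorem \ref{thm:main} force $\eps_0<1$. The
vector $y$ of proposition \ref{prop:red} satisfies $y_i>x_i+\eps_0$, so $D(y)$
is nef and big by proposition \ref{prop:nef}. Proposition \ref{prop:red} then
gives theorem \ref{thm:main}. \qed

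\medskip
For theorem \ref{thm:equal} we first need a rough bound, in order to control
$\kappa$. We call a number $x$ effective if the vector $(x,\dots,x)$ is.

\begin{lm}\label{lm:rough}
If $x<1$ is effective in $\PP^d$, then $r(1-x)^d\leq3d\log(d+1)$.
\end{lm}

\begin{proof}
Endow the forms of degree $\delta$ with a unitarily invariant hermitian
product, and let $\mu\leq\delta$. Let $P_p$ be the orthogonal projector whose
kernel consists of the forms with multiplicity at least $\mu$ at $p$. By
Schur's lemma, the average of $P_p$ over $p\in\PP^d$ is the scalar
$\rho=N(\mu-1)/N(\delta)$. If $Q$ is the orthogonal projector on a subspace
$A$, then $\mathrm{rank}(P_pQ)\geq\mathrm{tr}(P_pQ)$, and the average of this
trace is $\rho\dim A$. So a general point imposes at least $\rho\dim A$
conditions on $A$, and
$$l(d,\delta,\mu^r)\leq(1-\rho)^rN(\delta).$$
Let $0\neq F\in W_k(x)$ with $kx$ integral. Take $\delta=(d+1)mk$ and
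$\mu=dmk(1-x)$. The multiples of $F^{dm}$ show that
$l(d,\delta,\mu^r)\geq N(mk)$. When $m\to\infty$, $\rho$ tends to
$\big(\frac d{d+1}\big)^d(1-x)^d\geq(1-x)^d/3$. We obtain
$(d+1)^{-d}\leq\exp(-r(1-x)^d/3)$.
\end{proof}

Let now $r\geq100d^4$, and let $x_*$ be the infimum of the effective numbers.
Counting conditions shows that $x_*<1$. Put
$B=\log\big(r/(3d\log(d+1))\big)$. Since
$3\log(d+1)\leq3d^{3/4}\leq(r/d)^{1/4}$, we have
$B\geq\frac34\log(r/d)\geq5$. Lemma \ref{lm:rough} gives
$1-x_*\leq\exp(-B/d)$, whence
\begin{equation}\label{eq:xstar}
1/x_*\leq1+d/B\leq d .
\end{equation}
For every effective $x$ we have $\kappa(x)<1/x$. So we may apply theorem
\ref{thm:main} with $R=r$ and $\kappa=\lceil d/B\rceil\leq d/2$. Then
$$
\eps_0\leq\frac{4d^2}r\Big(\frac rd\Big)^{1/B}\leq4\exp(4/3)\frac{d^2}r<\eps .
$$
Take $x$ close to $x_*$, and give multiplicity zero to $r-k$ of the points.
For $0\leq\mu\leq\delta$ and all $k\leq r$, we get:
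\begin{equation}\label{eq:exact}
l(d,\delta,\mu^k)=\lambda(d,\delta,\mu^k)\qquad\mbox{if}\quad
\frac{\delta-\mu+1}{\delta+d+1}\geq x_*+\eps .
\end{equation}
It remains to compare $x_*$ with $x_0=1-\sigma$.

\medskip\noindent
\underline{The inequality $x_0<x_*+\eps$.}
We may assume $x_*+\eps<1$. Let $x\in(x_*+\eps,1]$ be rational, and let
$\delta$ tend to infinity through sufficiently divisible values, with
$\mu=(1-x)\delta$. If $x'<x$ is effective, multiplying an element of
$W_{(1-x+x')\delta}(x')$ by arbitrary forms shows that
$l(d,\delta,\mu^r)\geq N((x-x')\delta)$. With (\ref{eq:exact}) this gives
$\phi(1-x)\geq(x-x_*)^d$. By continuity $\phi(1-x)>0$ on $[x_*+\eps,1]$, which
proves the inequality.

\medskip\noindent
\underline{The inequality $x_*\leq x_0$.}
Suppose that $x_0<x_*$. By (\ref{eq:xstar}),
$x_*/(1-x_*)\geq x_*+1/d^2>x_*+\eps$. Choose a rational $x\in(x_0,x_*)$ with
$x/(1-x)>x_*+\eps$. Let $\delta$ be large and divisible, $\mu=(1-x)\delta$ and
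$e=\delta-\mu+1$. Denote by $A_k(m)$ the space of forms of degree $m$ killed by
$\partial_1^e,\dots,\partial_k^e$. For $k\leq r$ we have
$$
\dim A_k(\delta-e)=\sum_j(-1)^j\binom kjN(\delta-e-je).
$$
This is trivial if $\delta-e<e$. Otherwise it follows from (\ref{eq:exact}) in
degree $\delta-e$, because $e/(\delta-e+d+1)$ tends to $x/(1-x)$. Now
$A_{k+1}(\delta)$ is the kernel of
$\partial_{k+1}^e:A_k(\delta)\to A_k(\delta-e)$. Using
$\sum_{k<r}\binom kj=\binom r{j+1}$, we obtain
$$
l(d,\delta,\mu^r)\geq N(\delta)-\sum_{k=0}^{r-1}\dim A_k(\delta-e)
=\lambda(d,\delta,\mu^r).
$$
The right hand side is positive for large $\delta$, since $\phi(1-x)>0$. So
$x$ is effective, which contradicts $x<x_*$.

\medskip
As $1/\hat\alpha=1-x_*$, we have shown that
$\sigma\leq1/\hat\alpha<\sigma+\eps$, and (i) follows. The hypothesis of (ii)
reads $(\delta-\mu+1)/(\delta+d+1)\geq x_0+\eps$, so (ii) follows from
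(\ref{eq:exact}). \qed

\subsection{The case of unequal multiplicities}

We prove theorem \ref{thm:mixed}. To apply theorem \ref{thm:main} we round the
multiplicities, and we dispose of the small ones by collisions. By
\cite[Proposition 11]{Ev}, the monomial scheme with staircase
$\{\alpha\in\NN^d:\sum\lfloor\alpha_k/2\rfloor<\mu\}$ is a flat limit of unions
of $2^d$ fat points of multiplicity $\mu$. It contains the fat point of
multiplicity $2\mu$, and is contained in that of multiplicity $2\mu+d$.
Semi-continuity gives two consequences.
\begin{itemize}
\item[(a)] A non-empty system remains non-empty if $2^d$ of its points, of
multiplicity $\mu$, are replaced by one point of multiplicity $2\mu$.
\item[(b)] If general fat points impose independent conditions on a given
space of forms, this remains true when one of them, of multiplicity $2\mu+d$,
is replaced by $2^d$ general points of multiplicity $\mu$.
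\end{itemize}

Fix $\beta>0$ with $8^\beta(1-\xi/2)<1$, and put
$$
b=\lfloor\beta d\rfloor,\qquad\omega=2^{-b},\qquad R=4^b,\qquad
\kappa=\lceil2/\xi\rceil,\qquad\eps_1=d^2\omega .
$$
For large $d$ we have $\kappa\leq d/2$ and
$\eps_0\leq4d^{3/2}\omega<\eps_1$. We call a quantity \emph{negligible} if it
is $O(\exp(-c'd))$, with $c'>0$ and the implied constant depending only on
$\xi$. The constant $c$ of the theorem is chosen smaller than the finitely
many exponents $c'$ which occur below. We round to the grid
$$
\mathcal G=\{2^jk:\ j\in\ZZ,\ k\in\NN,\ 2^b\leq k<2^{b+1}\}.
$$
It is stable under doubling, and has $2^b$ elements in each interval $[u,2u)$.
Consecutive elements have ratio at most $1+\omega$, and rounding a positive
integer up to $\mathcal G$ gives an integer.

\medskip\noindent
\underline{Proof of (i).}
Suppose that $l\neq0$. Discard the points of multiplicity zero and put
$m_i=\mu_i/\delta\leq1-\xi$. We must show that $s=\sum m_i^d$ exceeds $1$ by at
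most a negligible quantity. The following operations keep the vector
$(1-m_i)$ effective.
\begin{itemize}
\item Round the $m_i$ down to $\mathcal G$. This divides $s$ by at most
$(1+\omega)^d$.
\item As long as a value $m<1/8$ occurs $2^d$ times, replace $2^d$ such points
by one with value $2m$, using (a). This does not change $s$.
\item Discard the remaining values below $1/8$, and then the values which
occur fewer than $R$ times. The loss is at most
$2^{b+1}4^{-d}+3\cdot8^b(1-\xi)^d$, which is negligible.
\end{itemize}
We may thus assume that $1/8\leq m_i\leq1-\xi$ and that each value occurs at
least $R$ times. If $s>3$, remove the points one by one, removing at once the
last $R$ points of each value. Each removal lowers $s$ by less than $1$, so we
reach $2<s\leq3$. It is therefore enough to prove the bound when $s\leq3$.

Put $m_i'=m_i-\eps_1$ and $y_i=1-m_i'\geq\xi$. Apply theorem \ref{thm:main} to
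the multiplicities $m_i'k$ in degree $k$, and let $k\to\infty$. Since
$l\geq0$, we get
$$
0\leq1-\sum_i{m_i'}^d+\sum_{|T|\geq2}(1-y_T)_+^d .
$$
We have $1-y_i-y_j=m_i'm_j'-y_iy_j\leq(1-\xi^2)m_i'm_j'$. It follows that
$(1-y_T)_+\leq(1-\xi^2)\prod_{i\in T}m_i'$ for $|T|\geq2$. So the last sum is at
most $(1-\xi^2)^d\exp(3)$. As $m_i'\geq(1-8\eps_1)m_i$, we conclude that
$$
s\leq(1-8\eps_1)^{-d}\big(1+(1-\xi^2)^d\exp(3)\big),
$$
which is the required bound.

\medskip\noindent
\underline{Proof of (ii).}
Put $\Delta=\delta+d+1$, and let $\nu_i$ be $\mu_i+d$ rounded up to
$\mathcal G$. Call the point $p_i$ \emph{small} if $\nu_i<\xi\Delta/4$, and
\emph{large} otherwise. We modify the list of the $\nu_i$ in two ways.
\begin{itemize}
\item Go through the values $\nu<\xi\Delta/4$ in increasing order. For each
one, add fewer than $2^d$ points to make its number of occurrences divisible
by $2^d$, and replace each group of $2^d$ points by one point with value
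$2\nu$. At the end, the small points have been replaced by \emph{merged}
points, with values in $[\xi\Delta/4,\xi\Delta/2)$.
\item Add $R$ \emph{auxiliary} points for each value which now occurs.
\end{itemize}
For large $d$ all the values are at most $(1-\xi/2-\eps_1)\Delta$. The rounding
multiplies $\sum((\mu_i+d)/\Delta)^d$ by at most $(1+\omega)^d$. The two
operations add at most $2^{b+1}(\xi/2)^d$ and $O(8^b(1-\xi/2)^d)$, which are
negligible. Replacing each $\nu_j/\Delta$ by $\nu_j/\Delta+\eps_1$ multiplies
the sum by at most $(1+4\eps_1/\xi)^d$. By the hypothesis and the choice of
$c$, the new list satisfies
$$\sum_j(\nu_j/\Delta+\eps_1)^d<1.$$
Counting conditions, we see that the vector $x_j=1-\nu_j/\Delta-\eps_1\geq\xi/2$
is effective. By theorem \ref{thm:main}, $l=\lambda$ in degree $\delta$ for
every choice of multiplicities bounded by the $\nu_j-d$.

Let $A$ be the space of forms of degree $\delta$ with multiplicity at least
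$\mu_i$ at each large point. The equality $l=\lambda$ holds for $A$. It also
holds for the subspace of $A$ obtained by imposing multiplicity $\nu_j-d$ at
each merged point. In this second system, a merged point $j$ and any other
point $i$ satisfy $e_i+e_j\geq\xi\Delta+(1-\xi/2)\Delta>\delta$. So $j$ enters
$\lambda$ only through the term $T=\{j\}$, which is minus the length of the
fat point. This means that the merged points impose independent conditions on
$A$.

Apply (b) repeatedly, and then pass to a subscheme. We find that the small
points, with their multiplicities $\mu_i$, impose independent conditions on
$A$. For the same reason as above, they enter
$\lambda(d,\delta,\mu_1,\dots,\mu_r)$ only through their lengths. Hence
$l(d,\delta,\mu_1,\dots,\mu_r)=\lambda(d,\delta,\mu_1,\dots,\mu_r)$. \qed

\end{document}
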